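# PURE SHEAVES ON A CURVE AND NON-COMMUTATIVE FOURIER TRANSFORM

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathscr F$ be a pure $\ell$-adic sheaf on a curve over $\mathbf F_q$, and let $\varphi$ be a rational map from the curve to an algebraic group $G$. When $G$ is commutative, Deligne's theorem bounds the Fourier coefficients of the trace function of $\mathscr F$ by $n\sqrt q$, where $n$ is the critical degree of the Abel–Jacobi morphism. We prove a bound of the same shape, in operator norm, for every algebraic group $G$ and every unitary representation of $G(\mathbf F_q)$. The constant depends neither on the group nor on the representation. The sheaf is assumed irreducible, with infinite global monodromy and finite local monodromy at the poles of $\varphi$. The proof establishes an inequality of Hodge index type for curves on a surface with coefficients in a pure sheaf.

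## Contents

Introduction
1. The estimate
2. Intersection numbers with coefficients
3. The diagonal and the graph of Frobenius
4. Tensor powers

Appendix A. Two lemmas on monodromy

## Introduction

**0.1.** Let $\mathscr F$ be a sheaf of generic rank $r$ on a projective curve $X$ of genus $g$, with local conductors $a_x$, and put $n_{\mathscr F}=r(2g-2)+\sum a_x$. For tame $\mathscr F$, Orgogozo and Riou compute the characteristic cycle of the symmetric powers $\mathscr F^{\langle n\rangle}$ ([Orgogozo and Riou 2023]). They deduce two theorems of Deligne: the Abel–Jacobi morphism is locally acyclic for $\mathscr F^{\langle n\rangle}$ when $n>n_{\mathscr F}$, and the determinant of cohomology is read off in degree $n_{\mathscr F}$.

Over $\mathbf F_q$, the integer $n_{\mathscr F}$ is the degree of the $L$-function of $\mathscr F$ twisted by a character $\chi$ of the Picard group, at least for $\mathscr F$ geometrically irreducible of rank $\geqslant2$. If $\mathscr F$ is pure of weight $0$, then [Deligne 1980] gives
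$$\Big|\sum_{x\in X(\mathbf F_q)}t_{\mathscr F}(x)\chi(x)\Big|\leqslant n_{\mathscr F}\sqrt q .$$
The same holds for a generalized Jacobian of modulus $\mathfrak m$, with $n_{\mathscr F}+r\deg\mathfrak m$ in place of $n_{\mathscr F}$.

**0.2.** Now replace the Jacobian by an arbitrary algebraic group $G$, and $\chi$ by a unitary representation $\pi$ of $G(\mathbf F_q)$. The product map $X^n\dashrightarrow G$ no longer factors through the symmetric power, and the operator $\sum t_{\mathscr F}(x)\pi(\varphi(x))$ is not governed by an $L$-function. Theorem 1.1.3 says that the estimate survives, with nearly the same constant.

For example, let $R$ be any finite $\mathbf F_q$-algebra, let $\varphi\in R[x]$ be invertible with $\deg\varphi+\deg\varphi^{-1}\leqslant e$, where $e\geqslant1$, and let $\psi$ be a non-trivial additive character. For $r\geqslant 2$ and every unitary representation $\pi$ of $R^\times$,
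$$\Big\|\sum_{x_1,\dots,x_r\in\mathbf F_q^\times}\psi(x_1+\dots+x_r)\,\pi\big(\varphi(x_1\cdots x_r)\big)\Big\|\leqslant r(e+4)\,q^{r/2}.\tag{0.2.1}$$
One may fix $q$ and take $R=\mathrm M_N(\mathbf F_q[t]/P)$, with $N$ and $P$ arbitrary.

For commutative groups, see [Forey, Fresán and Kowalski 2021]. General bounds for Betti numbers, such as those of [Sawin et al. 2023], depend on the ambient dimension and do not give this uniformity. The uniform non-commutative estimates that we know in the literature concern special groups and coefficients of rank one. They come from Hecke operators or Bruhat–Tits quotients ([Morgenstern 1994], [Pham and Xue 2026], [arXiv:2612.41063]).

**0.3.** We start from Weil's proof of the Riemann hypothesis for curves ([Weil 1948], [Grothendieck 1958]). On a Lang covering of $X\times X$, the diagonal and the graph of Frobenius split, and our operator is the intersection matrix of their components. Hecke operators arise similarly in [Tian and Xiao 2019]. If $\mathscr F$ had finite monodromy, one could apply the Hodge index theorem on a further covering. In general the curves carry sections of $\mathscr F^\vee\boxtimes\mathscr F$, and that theorem is not available.

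We replace it by the following argument. An additive twist puts the cohomology of the surface in a pure family, in which the two kinds of classes are exactly the invariants along two subvarieties (§3). We pull a tensor power of this family back to an auxiliary surface carrying a contractible configuration of curves. The decomposition theorem makes the intersection form of that configuration non-degenerate, a relation emphasized in [de Cataldo and Migliorini 2002]. This gives a crude inequality whose loss is only polynomial in the tensor exponent, and the loss disappears as in [Deligne 1974] (§4).

Non-degeneracy excludes only *rational* values of a parameter. We therefore use all Galois conjugates of $\mathscr F$ at once, by Lafforgue's theorem. Over $\mathbf C$, the analogous positivity would come from harmonic metrics ([Corlette 1988]).

**0.4.** The result falls short of the commutative one in two respects. The constant has an extra term, equal to $4r$ in the usual case on the projective line. We also do not treat infinite local monodromy at the poles of $\varphi$. Elsewhere the ramification is arbitrary.

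**Conventions.** We write $k=\mathbf F_q$ and $\Lambda=\overline{\mathbf Q}_\ell$, and we identify $\Lambda$ with $\mathbf C$. Points, cohomology and monodromy are geometric unless stated otherwise. A pure sheaf is one that comes from a finite field and is pure there. Tate twists are omitted, but are counted in weights.

## 1. The estimate

### 1.1. Statements.

**1.1.1.** Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over $k$. Let $U$ be a dense open subset and $S=X-U$. Let $G$ be a smooth connected algebraic group over $k$, and $\varphi:U\to G$ a $k$-morphism.

To blow up a smooth surface *$m$ times along* a smooth curve $D$ at a point $x$ means to blow up $x$, then the point above $x$ on the strict transform of $D$, and so on. If $(t,v)$ are coordinates with $D=\{v=0\}$, the last point has coordinates $(t,v/t^m)$.

**1.1.2. Definition.** *Let $\mathfrak m=\sum m_s s$ be an effective divisor with support $S$. Blow up $X\times X$ along the diagonal, $m_s$ times at each point $(s,s)$. We call $\mathfrak m$ a* left *(resp.* right*)* modulus *of $\varphi$ if $\varphi(y)^{-1}\varphi(x)$ (resp. $\varphi(x)\varphi(y)^{-1}$) is regular along the strict transform of the diagonal.*

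These blow-ups are the ones used to bound ramification in [Saito 2017]. Any larger divisor with the same support is again a modulus.

Let $\mathscr F$ be the middle extension to $U$ of a lisse sheaf of rank $r$ on a dense open subset $U^\circ$, defined over $k$, geometrically irreducible and pure of weight $0$. Let $t_{\mathscr F}$ be its trace function, and put
$$a_x=r-\dim\mathscr F_x+\mathrm{Sw}_x\mathscr F,\qquad n_{\mathscr F,\mathfrak m}=r(2g-2+\deg\mathfrak m)+\sum_{x\in U}a_x .$$

Choose $f\in k(X)$ whose polar divisor $Z$ is reduced, very ample, contained in $U^\circ$ and without $k$-rational point. Put $\rho=r\deg Z$. If $q^2>g+1$, the sum of any $g+1$ distinct closed points of degree $2$ of $U^\circ$ is such a divisor: each point fails to be a pole for a proportion $q^{-2}$ of the functions in $H^0(X,\mathscr O(Z))$.

**1.1.3. Theorem.** *Let $\mathfrak m$ and $\mathfrak m'$ be a left and a right modulus of $\varphi$. Assume that*

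*(i) the geometric monodromy group of $\mathscr F$ is infinite;*

*(ii) at each $s\in S$, inertia acts on $\mathscr F$ through a finite quotient, with slopes at most $\min(m_s,m'_s)-1$.*

*Then, for every unitary representation $\pi$ of $G(k)$,*
$$\Big\|\sum_{x\in U(k)}t_{\mathscr F}(x)\,\pi(\varphi(x))\Big\|\leqslant\sqrt{(n_{\mathscr F,\mathfrak m}+2\rho)(n_{\mathscr F,\mathfrak m'}+2\rho)}\ \sqrt q .$$

The proof occupies §§2–4.

### 1.2. Consequences.

**1.2.1. Corollary.** *Let $R$, $\varphi$, $e$ and $\pi$ be as in 0.2. Let $\mathscr F$ be as above on $U=\mathbf A^1$, and lisse at some closed point of degree $2$. Assume that it has infinite monodromy, and finite local monodromy at $\infty$ with slopes $\leqslant e$. Then*
$$\Big\|\sum_{x\in k}t_{\mathscr F}(x)\pi(\varphi(x))\Big\|\leqslant\Big(r(e+3)+\sum_{x\in\mathbf A^1}a_x\Big)\sqrt q .$$

*Proof.* Let $G$ be the group of units of $R$. We have $\varphi(y)^{-1}\varphi(x)=1+(x-y)P(x,y)$ with $\deg P\leqslant e-1$. Put $x=1/t$ and $y=1/(t+t^{e+1}u)$. Then $x-y=t^{e-1}u/(1+t^eu)$, so the expression is regular near $t=u=0$ and equals $1$ on $u=0$. Thus $(e+1)\infty$ is a left modulus, and likewise a right one. Take $\deg Z=2$. ∎

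The Kloosterman sheaf of rank $r\geqslant2$ has a single unipotent Jordan block at $0$. At $\infty$ its inertia representation is irreducible, hence of finite image, with slope $1/r$ ([Katz 1988]). The corollary therefore applies, with $a_0=r-1$. After normalization to weight $0$, the term $x=0$ has norm at most $1$. This gives (0.2.1).

**1.2.2. Corollary.** *Let $\theta_x\in[0,\pi]$, for $x\in k^\times$, be the angles of the Kloosterman sums of rank $2$. For every interval $\mathcal I$, of Sato–Tate measure $\mu(\mathcal I)$, one has*
$$\Big\|\sum_{\theta_x\in\mathcal I}\pi(\varphi(x))-\mu(\mathcal I)\sum_{x\in k^\times}\pi(\varphi(x))\Big\|\ll e^{1/2}q^{3/4},$$
*with an absolute implied constant.*

*Proof.* Let $P^\pm=\sum_{j\leqslant N}c_j^\pm\chi_j$ be the Beurling–Selberg majorant and minorant of the indicator of $\mathcal I$, expanded in characters of $\mathrm{SU}(2)$. They satisfy $c_0^\pm=\mu(\mathcal I)+O(1/N)$ and $c_j^\pm=O(1/j)$. Replacing the indicator by $P^+$ changes the operator by at most $\sum_x(P^+-P^-)(\theta_x)$ in norm.

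The Kloosterman sheaf has monodromy $\mathrm{SL}_2$. We apply 1.2.1 to its symmetric powers, for $\pi$ and for the trivial representation. The total error is $O(q/N+Ne\sqrt q)$, and we optimize $N$. ∎

### 1.3. Conjugate sheaves.

After a constant twist of absolute value $1$, we may assume that $\det\mathscr F$ has finite order. By [Lafforgue 2002, VII.6], its Frobenius eigenvalues are then algebraic. Moreover, for each automorphism $\sigma$ of $\overline{\mathbf Q}\subset\Lambda$, there is a sheaf $\mathscr F^\sigma$, pure of weight $0$, with the conjugate eigenvalues.

The local Weil–Deligne representations of $\mathscr F$ and $\mathscr F^\sigma$ are conjugate at all places, up to Frobenius semisimplification ([Deligne 1973, 9.8] and [Deligne 1980, 1.8.4]). Conjugation preserves geometric irreducibility and, by Chebotarev's theorem, finiteness of the monodromy. Hence $\mathscr F^\sigma$ satisfies the hypotheses of 1.1.3, with the same numerical invariants.

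## 2. Intersection numbers with coefficients

### 2.1. Formalism.

**2.1.1.** Let $Y$ be a smooth surface over $\bar k$, and $\mathscr A$ a lisse sheaf on a dense open subset $j:Y^\circ\to Y$. Put $I(\mathscr A)=j_{!*}(\mathscr A[2])[-2]$. Its cohomology sheaves are $j_*\mathscr A$ in degree $0$ and a punctual sheaf in degree $1$. Its cohomology with support in a point vanishes in degrees $\leqslant2$.

Let $D$ be a curve all of whose components meet $Y^\circ$. By the last property and purity, $H^2_D(Y,I(\mathscr A))$ injects into the space of sections of $\mathscr A$ on the smooth part of $D\cap Y^\circ$. We call these simply sections on $D$, and write $[D,s]$ for the class with image $s$. For complete curves, the pairing $I(\mathscr A)\otimes I(\mathscr A^\vee)\to\Lambda$ defines intersection numbers $[D,s]\cdot[D',s']$.

Let $D$ be smooth and irreducible. A section $s$ on $D$ is *flat* at $x\in D$ if it is invariant under the local fundamental group of $Y^\circ$ at $x$. If $s$ is flat everywhere, it belongs to $H^0(D,I(\mathscr A))$, and $[D,s]$ is its product with the class of $D$. Hence
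$$[D,s]\cdot[D,s']=\langle s,s'\rangle\,D^2.\tag{2.1.1.1}$$
Similarly, a transverse intersection point of two curves, at which $s$ and $s'$ are flat, contributes $\langle s,s'\rangle$.

**2.1.2.** Call $\mathscr A$ *locally pure* if, on each strict henselization of $Y$, it is isomorphic to the restriction of a direct sum of pure sheaves. Let $\tilde Y\to Y$ be a sequence of blow-ups. The direct image of $I(\mathscr A)[2]$ from $\tilde Y$ is perverse. By the decomposition theorem [BBD, 5.3.8], it is canonically the sum of $I(\mathscr A)[2]$ and a punctual sheaf.

By Lemma A.1, every section $s$ on $D$ becomes flat on the strict transform $\tilde D$ after enough blow-ups. We may then decompose $[\tilde D,s]=[D,s]+\sum_xw_x(s)$, with $w_x(s)$ in the punctual summand. In particular $[D,s]$ exists for every $s$. For any $\tilde Y$, putting $c_x(s,s')=-\langle w_x(s),w_x(s')\rangle$, we get
$$[D,s]\cdot[D',s']=[\tilde D,s]\cdot[\tilde D',s']+\sum_xc_x(s,s').\tag{2.1.2.1}$$

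The correction $c_x$ depends only on the strict henselization at $x$. It satisfies $c_x(u(s),s')=c_x(s,u^\vee(s'))$ for every morphism $u$ of locally pure sheaves defined there. The same is true of the contribution of an isolated intersection point. We refer to these properties as *locality*.

**2.1.3.** Suppose that $\mathscr A$ becomes constant on a finite normal Galois covering $Y'$ of the strict henselization at $x$, étale over $Y^\circ$. A section $s$ on $D$ then gives vectors $s(b)$, indexed by the branches $b$ of the inverse image of $D$.

The intersection cohomology of a normal surface realizes the intersection theory of [Mumford 1961]. On the normalization of $\tilde Y\times_YY'$, write the pull-back of $b$ as $\tilde b+e_b$, where $e_b$ is an effective exceptional $\mathbf Q$-divisor. Then
$$c_x(s,s')=\sum_{b,b'}\mu(b,b')\,\langle s(b),s'(b')\rangle,\qquad\mu(b,b')=-\frac{e_b\cdot e_{b'}}{\deg Y'}.\tag{2.1.3.1}$$
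The matrix $\mu$ is rational and positive semidefinite. Its entries are non-negative, because $-e_b\cdot e_{b'}=e_b\cdot\tilde b'$.

### 2.2. The diagonal.

Let $\Delta\subset X\times X$ be the diagonal and $\Phi=\{y=\mathrm{Fr}\,x\}$ the graph of Frobenius. The map
$$\tau(x,y)=(y,\mathrm{Fr}\,x)$$
is a universal homeomorphism of degree $q$, with $\tau^*\Delta=\Phi$. It multiplies intersection numbers by $q$.

Let $\mathscr G$ be a lisse sheaf on an open curve, with quasi-unipotent local monodromy. Locally it is a sum of tensor products of a sheaf of finite monodromy and a unipotent Jordan block. Every such block occurs in a symmetric power of the Kloosterman sheaf. So $\mathscr G\boxtimes\mathscr G^\vee$ is locally pure.

**2.2.1. Lemma.** *Let $\mathscr G$ have rank $r$, conductor $a$ at $x$, and slopes $\leqslant m-1$ at $x$. After $m$ blow-ups along $\Delta$ at $(x,x)$, the identity section of $\mathscr G\boxtimes\mathscr G^\vee$ is flat, and $c(\mathrm{id},\mathrm{id})=rm-a$. After $qm$ blow-ups along $\Phi$, its inverse image under $\tau$ is flat, with correction $q(rm-a)$.*

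*Proof.* Let $t$ be a uniformizer at $x$. Let $L$ be the smallest Galois extension of the strictly local field over which $\mathscr G$ is unipotent. Write $e$ for its degree and $\varpi$ for a uniformizer, and put $i(\sigma)=v_L(\sigma\varpi-\varpi)$. By Herbrand's formula, the bound on the slopes says that
$$m_L:=em-\sum_{\sigma\neq1}i(\sigma)\ \geqslant\ \max\big(1,\max_{\sigma\ne1}i(\sigma)\big).$$

Mark the second factor by a prime, and put $\varpi'=\varpi+\varpi^{m_L}w$. The function $t'-t$ is a unit times $\prod_\sigma(\varpi'-\sigma\varpi)$. Hence $u=(t'-t)/t^m$ is a unit times $w$ near $\varpi=w=0$. So the chart $(\varpi,w)$ is the base change to $L$ of the chart $(t,u)$.

On the former chart, $\mathscr G\boxtimes\mathscr G^\vee$ is tame along the smooth divisor $\varpi=0$, so its monodromy is generated by that of the curve $w=0$. The inertia group of $u=0$ also surjects onto the Galois group of $L$. It therefore generates the whole local monodromy, which proves flatness. In the corresponding chart along $\Phi$, the map $\tau$ is $(t,u)\mapsto(t^q,u)$, up to exchanging the factors. Flatness along $\Phi$ follows.

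To compute $c$, we may replace $\mathscr G$ by its canonical extension to $\mathbf G_m$, which is tame at $\infty$ ([Katz 1986, 1.5.6]), with $x=0$. The self-intersection of the identity class is $\chi(\mathbf P^1,j_*\mathscr G)$ by [SGA 5 III, §4]. Blow up $m$ times at $0$ and once at $\infty$. Formulas (2.1.1.1) and (2.1.2.1) give
$$2r-a_0-a_\infty=r(2-m-1)+c_0+c_\infty .$$

If $\mathscr G$ is tame and $m=1$, the two local monodromies are dual, so $c_0=c_\infty$ by exchanging the factors. This proves the formula in that case. It therefore holds at $\infty$ in general, and hence at $0$. Along $\Phi$, the Euler characteristic and the self-intersection of the strict transform are both multiplied by $q$, and the same argument applies. ∎

### 2.3. Contractible curves.

**2.3.1. Lemma.** *Let $Y$ be projective and $\mathscr A$ pure. Let $D=\bigcup D_i$ be a connected union of smooth curves meeting $Y^\circ$, with negative definite intersection matrix. If $\sum[D_i,s_i]$ is orthogonal to $[D_j,s']$ for every $j$ and every section $s'$ of $\mathscr A^\vee$ on $D_j$, then all the $s_i$ vanish.*

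*Proof.* Over $\bar k$, such a curve can be contracted to a point of a normal surface ([Artin 1962, 2.9]). The direct image of $I(\mathscr A)[2]$ is perverse and pure, so it is the sum of an intermediate extension and a skyscraper sheaf. Hence $H^2_D(Y,I(\mathscr A))\to H^2(D,I(\mathscr A))$ is bijective. The target is dual to $H^2_D(Y,I(\mathscr A^\vee))$, which is spanned by the classes $[D_j,s']$. ∎

## 3. The diagonal and the graph of Frobenius

### 3.1. The intersection matrix.

**3.1.1.** Put $\Gamma=G(k)$ and $V=\Lambda^\Gamma$. Let $T$ be the operator $\sum_{x\in U(k)}t_{\mathscr F}(x)\varphi(x)$ in the left regular representation $V$. It suffices to bound $\|T\|$. We write $n=n_{\mathscr F,\mathfrak m}$ and $n'=n_{\mathscr F,\mathfrak m'}$.

Let $\mathscr L$ be the direct image of the constant sheaf under the Lang covering
$$\{(x,y,h)\in U\times U\times G:\ \mathrm{Fr}(h)=\varphi(y)^{-1}\varphi(x)\,h\}\longrightarrow U\times U,$$
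and put $\mathscr V=(\mathscr F^\vee\boxtimes\mathscr F)\otimes\mathscr L$ on $U^\circ\times U^\circ$. Over $\Delta$ the covering splits into the sheets $h=\gamma$, for $\gamma\in\Gamma$. Together with the identity of $\mathscr F$, these sheets give bases $(s_\gamma)$ and $(s'_\gamma)$ of the sections of $\mathscr V$ and $\mathscr V^\vee$ on $\Delta$.

In the variable $h'=\varphi(x)h$, the equation reads $\mathrm{Fr}(h')=\varphi(\mathrm{Fr}\,x)\varphi(y)^{-1}h'$. Thus *$\mathscr V$ is the inverse image under $\tau$ of the sheaf attached to $(\mathscr F^\vee,\varphi^{-1})$*. We call this the *symmetry*. It exchanges left and right moduli, and transports statements from $\Delta$ to $\Phi$. In particular it gives bases $(z_\gamma)$ and $(z'_\gamma)$ of the sections on $\Phi$, built from the sheets $h'=\gamma$ and the Frobenius structure of $\mathscr F$.

Write the intersection matrix of these classes on $X\times X$ as
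$$\begin{pmatrix}-Q_0&T_0^*\\T_0&-Q_0'\end{pmatrix}.$$
Its columns are indexed by the $s_\gamma,z_\gamma$ and its rows by the $s'_\gamma,z'_\gamma$. The next proposition shows that it is Hermitian, which justifies the notation.

**3.1.2. Proposition.** *One has*
$$\begin{pmatrix}-Q_0&T_0^*\\T_0&-Q_0'\end{pmatrix}=\beg in{pmatrix}-n&T^*\\T&-qn'\end{pmatrix}+K,$$
*where $K$ is Hermitian and positive semidefinite, with diagonal blocks $K_{11}\leqslant r\deg\mathfrak m$ and $K_{22}\leqslant qr\deg\mathfrak m'$. All entries are algebraic, and the matrices attached to $\mathscr F^\sigma$ are obtained by applying $\sigma$.*

*Proof.* For each $s\in S$, blow up $m_s$ times along $\Delta$ at $(s,s)$, and $qm'_s$ times along $\Phi$ at $(s,\mathrm{Fr}\,s)$. When $s$ is rational, the first blow-up is shared and separates the two curves. By the definition of the moduli, $\mathscr L$ extends to a lisse sheaf near $\tilde\Delta\cup\tilde\Phi$. By 2.2.1, our sections are flat at the points above $S$.

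We have $\tilde\Delta^2=2-2g-\deg\mathfrak m$. By 2.2.1, each ramified point $x\in U$ lowers the self-intersection of the identity class by $a_x$. The diagonal blocks on the blown-up surface are therefore $-n$ and, in the same way, $-qn'$.

The strict transforms meet only at the points $(x,x)$ with $x\in U(k)$. There the sheets $h=\gamma$ and $h'=\gamma'$ coincide exactly when $\gamma'=\varphi(x)\gamma$. The remaining factor is a Lefschetz–Verdier local term of Frobenius, hence the trace on the stalk ([Varshavsky 2007, 2.1.3]). It equals $t_{\mathscr F}(x)$ in one block and $t_{\mathscr F^\vee}(x)$ in the other. These numbers are complex conjugates, at ramified points as well ([Deligne 1980, 1.8.4]). This gives the stated formula, with $K$ the sum of the corrections above $S\times S$.

By hypothesis (ii), these corrections are given by (2.1.3.1). Each vector $s(b)$ is the tensor product of a basis vector of the permutation representation $\mathscr L$ and an isomorphism between stalks of $\mathscr F$. That isomorphism is induced by inertia and, on $\Phi$, by Frobenius. So $\langle s(b),s'(b')\rangle$ is a Kronecker symbol times $\chi(w_b^{-1}w_{b'})$, where $\chi$ is the character of $\mathscr F$ on the local Weil group.

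Inertia has finite image, and the Frobenius eigenvalues have absolute value $1$. Hence $\chi$ is a positive definite function, bounded by $r$. Schur's product theorem gives $K\geqslant0$. Algebraicity and conjugation follow from the same formula and from 1.3.

Finally, each entry of $K_{11}$ is at most $r$ times, in absolute value, the corresponding entry for the constant sheaf. For the constant sheaf, $\sum_\gamma s'_\gamma$ extends to a global section of $\mathscr L$. By locality, the row and column sums of that matrix equal $\Delta^2-\tilde\Delta^2=\deg\mathfrak m$. This bounds $K_{11}$, and the same argument bounds $K_{22}$. ∎

We put
$$Q=Q_0+2\rho,\qquad Q'=Q'_0+2q\rho .$$
These matrices are positive definite, because $Q_0\geqslant r(2g-2)$, $Q_0'\geqslant qr(2g-2)$ and $\deg Z\geqslant2$.

### 3.2. A pure family.

Let $B$ be the affine space $H^0(X,\mathscr O(Z))$ over $k$. For $A\in B$, let $\mathscr E_A$ be the Artin–Schreier sheaf $\mathscr L_\psi(A)$ on $X-Z$, extended by zero. We consider on $X\times X$ the family
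$$\mathscr V_{A,A'}=I(\mathscr V)\otimes(\mathscr E_A\boxtimes\mathscr E_{-A'}),\qquad(A,A')\in B\times B,$$
and the dual family, formed with $\mathscr V^\vee$ and $\psi^{-1}$.

Let $W$ be the complement of the finite set $(Z\times S)\cup(S\times Z)$ in $X\times X$. It contains $\Delta$ and $\Phi$, and the family vanishes outside $W$. Let $B_1$ be the diagonal and $B_2$ the graph of Frobenius in $B\times B$.

**3.2.1. Proposition.** *There is a dense open subset $B^\circ\subset B$ such that the groups $H^2_c(W,\mathscr V_{A,A'})$ form a lisse sheaf on $B^\circ\times B^\circ$. Its quotient $\mathscr H$ by the kernel of the cup product with the dual family is pure.*

*The classes of the $s_\gamma$ and $s'_\gamma$ form bases of the sections of $\mathscr H$ and $\mathscr H^\vee$ on $B_1$, with pairing matrix $-Q$. The classes of the $z_\gamma$ and $z'_\gamma$ do the same on $B_2$, with matrix $-Q'$.*

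*Proof.* Choose $B^\circ$, defined over $k$, such that its members have a pole at every point of $Z$. By [SGA 4½, Th. finitude, 2.13], we may also assume that $I(\mathscr V)\otimes\mathrm{pr}_1^*\mathscr E_A$ and $I(\mathscr V)\otimes\mathrm{pr}_2^*\mathscr E_{-A}$ are universally locally acyclic over $B^\circ$, and likewise for the dual family.

Away from $Z\times Z$, one of the two twists is lisse. At a point of $Z\times Z$, the sheaf $\mathscr V$ is lisse, and the twist is a constant family in the coordinates $1/A(x)$ and $1/A'(y)$. The family is thus universally locally acyclic over $B^\circ\times B^\circ$, and its cohomology is lisse. Both sheaves $H^2_c$ have weights $\leqslant2$, and the cup product takes values in weight $4$. Hence $\mathscr H$ is pure of weight $2$.

For $A=A'\in B^\circ$, the twist amounts on $W$ to replacing $\mathscr F$ by $\mathscr F\otimes\mathscr L_\psi(-A)$. This adds the conductor $2r$ at each point of $Z$, and leaves $K_{11}$ unchanged. We obtain classes $s_\gamma,s'_\gamma$ with pairing $-Q_0-2\rho$. They form sections on $B_1$, since near $\Delta$ the family is étale-locally constant up to a lisse twist. They are linearly independent, since $Q$ is invertible.

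It remains to show that the space of sections has dimension at most $|\Gamma|$. Put $l=\dim B$. For $x,y\notin Z$, the linear form $A\mapsto A(x)-A(y)$ is zero only if $x=y$, because $Z$ is very ample. Integrating first over $A$ gives
$$H_c^{2l+2}(X\times X\times B,\ \mathscr V_{A,A})=H^2_c(\Delta-Z,\ I(\mathscr V))(-l).$$
The right-hand side is a quotient of the coinvariants of $\mathscr V$ on $\Delta$, so it has dimension at most $|\Gamma|$.

Now integrate first over $X\times X$. In the Leray spectral sequence, $E_2^{2l,2}$ surjects onto the coinvariants of $\mathscr H$ on $B_1$, placed in weight $2l+2$. No differential leaves this term, and those arriving come from weights $\leqslant2l+1$. So these coinvariants have dimension at most $|\Gamma|$. Since $\mathscr H|_{B_1}$ is geometrically semisimple, the same bound holds for its invariants and for those of its dual. The case of $B_2$ follows by the symmetry. ∎

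### 3.3. The family near the origin.

The untwisted sheaf corresponds to the origin of $B\times B$, where $\mathscr H$ is not lisse. We describe the part of the degeneration that our classes see.

Let $\Omega$ be the strict henselization at the origin of the plane with coordinates $(a,b)$. Let $D_1=\{b=a\}$ and $D_2=\{b=a^q\}$. Let $\theta,\theta':\Omega\to B$ be maps with value $f$ at the origin, such that $\theta'=\theta$ on $D_1$ and $\theta'=\mathrm{Fr}\circ\theta$ on $D_2$. Assume that $(a\theta,b\theta')$ sends the generic points of $D_1$ and $D_2$ into $B^\circ\times B^\circ$. We still write $\mathscr H$ for the inverse image under this map.

Let $J$ be the non-trivial unipotent tame sheaf of rank $2$ on $\mathbf G_m$. The sheaf $\mathscr B_1=\Lambda\oplus(J\boxtimes J^\vee)$ and its dual have the section $\mathbf 1=(1,\mathrm{id})$ on $D_1$. Its inverse image $\mathscr B_2$ under $(a,b)\mapsto(b,a^q)$ has the corresponding section on $D_2$.

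**3.3.1. Proposition.** *There are morphisms $V\otimes\mathscr B_i\xrightarrow{\iota_i}\mathscr H\xrightarrow{p_i}V\otimes\mathscr B_i$, for $i=1,2$, with the following properties. The maps $\iota_1,\iota_2,p_1^\vee,p_2^\vee$ send $\gamma\otimes\mathbf 1$ to $s_\gamma,z_\gamma,s'_\gamma,z'_\gamma$ respectively, and*
$$p_1\iota_1=-(Q_0\oplus\rho),\quad p_2\iota_2=-(Q'_0\oplus q\rho),\quad p_2\iota_1=T_0\oplus0,\quad p_1\iota_2=T_0^*\oplus0 .$$

*Proof. Step 1: one variable.* Let $\Xi$ be the complex of nearby cycles at $a=0$ of the family $\mathscr E_{af}$ on $X$. It equals $\Lambda$ away from $Z$. Near $Z$ the map $f$ is étale, and $\Xi$ comes from the nearby cycles of $\mathscr L_\psi(aw)$, extended by zero to $\mathbf P^1$. That complex has no global cohomology, so its stalk at $\infty$ is $\Lambda(-1)[-1]$. In particular, the monodromy of $\Xi$ is unipotent.

Put $\delta=\Lambda_Z[-1]$. Restriction to $Z$ and duality give maps $\mathrm{can}:\Xi\to\delta$ and $\mathrm{var}:\delta\to\Xi$. They identify the largest punctual quotient and subobject of the perverse sheaf $\Xi[1]$. The logarithm $N$ of the monodromy vanishes away from $Z$, so it factors through these maps.

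It is non-zero at each point of $Z$. Otherwise $\Xi$ would be pure there by Gabber's theorem ([Beilinson and Bernstein 1993, 5.1.2]), contrary to the stalk just computed. We normalize $\mathrm{var}$ so that $N=\mathrm{var}\circ\mathrm{can}$. For reasons of weight, $\mathrm{can}\circ\mathrm{var}=0$. The nearby cycles of $\mathscr E_{-af}$ form the dual complex $\Xi^\vee$, with monodromy $-N^\vee$.

*Step 2: two variables.* Adjoin to $\Omega$ the $\ell$-power roots of $a$ and $b$. Take the derived direct image of our family from the locus $ab\neq0$, and let $\Psi$ be its restriction to the closed fibre $W$. The natural map
$$I(\mathscr V)\otimes(\Xi\boxtimes\Xi^\vee)\longrightarrow\Psi,$$
defined by pull-back along $(\theta(x),a,\theta'(y),b)$, is an isomorphism. Indeed, if $x\notin Z$, the first twist is lisse. If $x\in Z$, then $y\in U$, the function $1/\theta(x)$ is an étale coordinate, and $I(\mathscr V)$ is locally independent of $x$. The same holds for $y$, so the assertion is the Künneth formula.

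Put $M=H^2_c(W,\Psi)$, and define $M'$ in the same way for the dual family. These spaces carry commuting monodromy operators $N_1,N_2$ of square zero, skew-adjoint for the cup product. Specialization gives morphisms from the corresponding local systems to $\mathscr H$ and $\mathscr H^\vee$, compatible with the pairings. A Frobenius element fixing the chosen roots grades $M$ and $M'$ by weight. The $N_i$ lower weights by $2$, and weight $w$ pairs only with weight $4-w$.

Put $L=H^2(W,\mathscr V\otimes(\delta\boxtimes\delta^\vee))$, a direct sum over $Z\times Z$. The maps $\mathrm{can}\boxtimes\mathrm{var}^\vee$ and $\mathrm{var}\boxtimes\mathrm{can}^\vee$ induce
$$\partial:M\to L,\qquad\varepsilon:L\to M,\qquad N_1N_2=-\varepsilon\partial .$$

We claim that $\partial$ maps the part of $M$ of weight $4$ onto $L$. Stratify $W$ by the lines $x\in Z$ and $y\in Z$. As the target of $\partial$, the space $L$ has weight $4$. The obstruction to surjectivity lies in $H^3_c$ of the open stratum and in $H^2_c$ of the lines. The first group has weights $\leqslant3$. The second is zero, because $\mathscr F$ is irreducible with infinite monodromy while $\mathscr L$ has finite monodromy. This proves the claim.

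*Step 3: the classes.* By the Künneth formula over a trait ([Illusie 1994, §4]), $\Psi$ is also the complex of nearby cycles along $D_1$, and along $D_2$. The class $s_\gamma$ is supported on the complete curve $\Delta$, so it comes from an element of $M$ of weight $2$. Away from $Z$, this element is the untwisted class. Near $(z,z)$, it is the section $s_\gamma$ times $\mathrm{id}\in\mathrm{End}(\Xi)=H^2_\Delta(\Xi\boxtimes\Xi^\vee)$. Consequently
$$N_1s_\gamma=-N_2s_\gamma=\varepsilon(l_\gamma),\qquad l_\gamma=s_\gamma\otimes\mathrm{id}_\delta\in L .$$

Choose $e_\gamma$ of weight $4$ with $\partial e_\gamma=l_\gamma$, and put
$$\beta_\gamma=(N_1-N_2)e_\gamma,\qquad\alpha_\gamma=s_\gamma-\beta_\gamma .$$
Then $N_1\alpha_\gamma=N_2\alpha_\gamma=0$. The stalk of $J\boxtimes J^\vee$ is free of rank one over $\Lambda[N_1,N_2]/(N_1^2,N_2^2)$, on a homogeneous generator $e$ with $(N_1-N_2)e=\mathrm{id}$. We define $\iota_1$ by $\gamma\otimes1\mapsto\alpha_\gamma$ and $\gamma\otimes e\mapsto e_\gamma$.

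We define $p_1^\vee$ in the same way from $M'$, where $\beta'_\gamma=(N_2-N_1)e'_\gamma$. We define $\iota_2$ and $p_2^\vee$ by the symmetry.

*Step 4: the pairings.* Each $\alpha$ is orthogonal to each $e'$ by weights, and to the images of the $N_i$ by adjunction. So the four composites are block diagonal. By weights again, their second blocks are determined by the numbers $\langle N_1N_2e,e'\rangle$, that is, by the pairings $\langle l,l'\rangle$.

For $\Delta$, the pairing $\langle l_\gamma,l'_{\gamma'}\rangle$ is zero if $\gamma\neq\gamma'$. If $\gamma=\gamma'$, it is the Euler characteristic of $\mathscr F\otimes\delta$, namely $-\rho$. Hence $\langle\beta_\gamma,\beta'_\gamma\rangle=2\langle l_\gamma,l'_\gamma\rangle=-2\rho$. The second block of $p_1\iota_1$ is therefore $-\rho$, and its first block is $-Q+2\rho=-Q_0$. The symmetry gives $p_2\iota_2$.

The elements $l$ attached to $\Delta$ are supported at the points $(z,z)$, and those attached to $\Phi$ at the points $(z,\mathrm{Fr}\,z)$. These sets are disjoint, since $Z$ has no rational point. The second blocks of $p_2\iota_1$ and $p_1\iota_2$ thus vanish. Their first blocks are then the cup products of the classes on $\Delta$ with those on $\Phi$. These are supported on $\Delta\cap\Phi$, where $\Psi=I(\mathscr V)$, so they equal $T_0$ and $T_0^*$. ∎

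## 4. Tensor powers

### 4.1. A crude inequality.

**4.1.1.** Let $E$ be the number field generated by the entries of $Q_0,Q'_0,T_0,T_0^*$. For each embedding $\sigma$ of $E$, choose a conjugate sheaf $\mathscr F^\sigma$, and let $\mathscr H^\sigma$ be the sheaf of 3.2.1 attached to it. We take the same open set $B^\circ$ for all $\sigma$.

Let $\omega$ be the image of the measure $(1+\cos\vartheta)\,d\vartheta/\pi$ on $[0,\pi]$ under $\xi=2\cos\vartheta$. It is a probability measure with support $[-2,2]$. Its $i$-th moment is $\binom i{\lfloor i/2\rfloor}$, which is the dimension of the invariants of $J^{\otimes i}$.

For an even integer $\nu\geqslant2$, define endomorphisms of $V^{\otimes\nu}$, with entries in $E$:
$$C=\int(Q_0+\rho\xi)^{\otimes\nu}d\omega,\qquad C'=q\int(Q'_0+q\rho\xi)^{\otimes\nu}d\omega,$$
$$\Theta_\infty=(Q^{\otimes\nu})^{-1}C,\qquad\Theta_y=(Q^{\otimes\nu})^{-1}\Big(C+T_0^{*\otimes\nu}\big(yQ'^{\otimes\nu}-C'\big)^{-1}T_0^{\otimes\nu}\Big).$$
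Here $y$ is an integer for which the inverse exists.

**4.1.2. Proposition.** *There is a polynomial $\Pi(\nu,d)$ with positive integer coefficients, depending on $\mathscr F,\varphi,f$, with the following property. Let $y=\infty$ or $y\geqslant\Pi(\nu,d)$. Let $\sigma_1,\dots,\sigma_d$ be embeddings of $E$, and let $\mu_i$ be an eigenvalue of $\sigma_i(\Theta_y)$. If $x=\mu_1+\dots+\mu_d$ is rational, then $x<\Pi(\nu,d)$.*

*Proof. Step 1: a sheaf on the plane.* Choose distinct $u_1,\dots,u_d\in\bar k$, with Lagrange polynomials $L_i$. In the $(u,v)$-plane, consider the lines $Y_0=\{v=0\}$ and $Y_i=\{u=u_i\}$, and the nodes $o_i=(u_i,0)$. Put
$$a_i=u-u_i+L_i(u)v,\qquad b_i=u-u_i+L_i(u)v^q .$$
These are coordinates at $o_i$, in which $Y_0$ is $b_i=a_i$ and $Y_i$ is $b_i=a_i^q$. On $Y_l$, for $l\neq0,i$, both equal the non-zero constant $u_l-u_i$.

For each pair $\lambda=(i,j)$ with $1\leqslant i\leqslant d$ and $1\leqslant j\leqslant\nu$, choose maps to $B$ of the form
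$$P_{\lambda0}(u)=f+(u-u_i)(w_{\lambda0}+uw'_{\lambda0}),\qquad P_{\lambda l}(v)=v(w_{\lambda l}+vw'_{\lambda l})\quad(1\leqslant l\leqslant d).$$
Put $\theta_\lambda=P_{\lambda0}+\sum_lL_lP_{\lambda l}$. Let $\theta'_\lambda$ be the same sum with $P_{\lambda i}$ replaced by $\mathrm{Fr}\circ P_{\lambda i}$.

The map $h_\lambda=(a_i\theta_\lambda,b_i\theta'_\lambda)$ has degree $O(d)$. It sends $Y_i$ to $B_2$ and all the other lines to $B_1$. At $o_i$ it has the form required in 3.3. We consider the pure sheaf
$$\mathscr A=\bigotimes_{\lambda=(i,j)}h_\lambda^*\mathscr H^{\sigma_i}.$$

Choose first the parameters with index $0$, then the others, in general position. The factor $(i,j)$ is then lisse at $o_l$ for $l\neq i$. By Lemma A.2, on each line the factors are generically lisse, and together they have the full product of the monodromy groups on $B_1$ or $B_2$. By 3.2.1, the sections of $\mathscr A$ on each line are therefore exactly $(V^{\otimes\nu})^{\otimes d}$, and likewise for $\mathscr A^\vee$.

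*Step 2: the surface.* Compactify the plane to $\mathbf P^1\times\mathbf P^1$. By A.1.1, applied to each of the $\nu d$ factors, $O(\nu d^2)$ blow-ups along each line make all these sections flat away from the nodes. We do not blow up the nodes.

Take $\Pi$ to be a sufficiently large multiple of $\nu d^2$, and suppose that $x\geqslant\Pi$. We first treat the case where $x$ is an integer and $y$ is finite. By blowing up further general points, we arrange that
$$Y_0^2=d-x,\qquad Y_i^2=q-y\quad(i\geqslant1).$$
These numbers are less than $-d$, so $\bigcup Y_l$ is negative definite.

*Step 3: the intersection matrix.* For an endomorphism $F$ of $V^{\otimes\nu}$ defined over $E$, let $F_{[i]}$ be the tensor product of $\sigma_i(F)$ in place $i$ and $\sigma_l(Q^{\otimes\nu})$ in each place $l\neq i$. Put $\mathbf Q_\otimes=\bigotimes_l\sigma_l(Q^{\otimes\nu})$.

By locality, we may compute at $o_i$ with the morphisms of 3.3.1. The sheaf $\mathscr B_1^{\otimes\nu}$ is the sum of the $J^{\otimes P}\boxtimes J^{\vee\otimes P}$ over the subsets $P\subset\{1,\dots,\nu\}$. By 2.2.1, one blow-up along $Y_0$ makes the sections flat. The summand $P$ contributes $\binom{|P|}{\lfloor|P|/2\rfloor}$ times the operator equal to $\rho$ in the places of $P$ and to $Q_0$ elsewhere. There is no sign, since $\nu$ is even.

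The total correction along $Y_0$ at $o_i$ is thus $C_{[i]}$. Likewise, $q$ blow-ups along $Y_i$ give the correction $C'_{[i]}$. Only the constant summand contributes to the intersection of $Y_0$ with $Y_i$. By (2.1.1.1) and (2.1.2.1), the non-zero blocks are:

| classes of $\mathscr A$ on | classes of $\mathscr A^\vee$ on | block |
|---|---|---|
| $Y_0$ | $Y_0$ | $-x\,\mathbf Q_\otimes+\sum_iC_{[i]}$ |
| $Y_i$ | $Y_i$ | $-(yQ'^{\otimes\nu}-C')_{[i]}$ |
| $Y_0$ | $Y_i$ | $(T_0^{\otimes\nu})_{[i]}$ |
| $Y_i$ | $Y_0$ | $(T_0^{*\otimes\nu})_{[i]}$ |

Let $v_i$ be an eigenvector for $\mu_i$. On $Y_0$, take the section $s_0=v_1\otimes\dots\otimes v_d$. On $Y_i$, take the section $s_i$ obtained from $s_0$ by applying $\sigma_i\big((yQ'^{\otimes\nu}-C')^{-1}T_0^{\otimes\nu}\big)$ in place $i$.

The class $\sum[Y_l,s_l]$ is orthogonal to the dual classes on $Y_i$ by construction. Its pairing with those on $Y_0$ is $(-x+\sum\mu_i)\mathbf Q_\otimes s_0=0$. This contradicts 2.3.1. If $y=\infty$, the same argument applies with the curve $Y_0$ alone.

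*Step 4: rational $x$.* Write $x=\lfloor x\rfloor+A/N$ with $0<A<N$, and carry out Step 2 with $\lfloor x\rfloor$. At each of $A$ general points of $Y_0$, blow up the point, then a general point of the new exceptional curve, and so on, $N$ times in all. This gives a chain $E_1,\dots,E_{N-1}$ of curves of self-intersection $-2$, on which $\mathscr A$ is constant.

Add these chains to the configuration, which remains negative definite. For each chain, add $\sum_j(1-j/N)[E_j,s_0]$ to our class. The new class is orthogonal to all dual classes on the chains. Each chain changes the block of $Y_0$ by $(-1+(1-1/N))\mathbf Q_\otimes=-\mathbf Q_\otimes/N$. We recover the table of Step 3 with the given $x$, and the same contradiction. ∎

### 4.2. End of the proof.

**4.2.1. Lemma.** *The matrices $Q_0$ and $Q_0'$, and all their conjugates, are positive semidefinite.*

*Proof.* Let $\lambda$ be an eigenvalue of $Q_0$. By 3.1.2, all its conjugates are real and greater than $-2\rho$. The number
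$$\mu=\int\Big(\frac{\lambda+\rho\xi}{\lambda+2\rho}\Big)^\nu d\omega$$
is an eigenvalue of $\Theta_\infty$, and all its conjugates are non-negative. Apply 4.1.2 to its images under the embeddings of $E(\lambda)$. Their sum is rational, so $\mu$ grows at most polynomially in $\nu$.

If $\lambda<0$, the fraction has absolute value greater than $1$ near $\xi=-2$, and $\mu$ grows exponentially. Hence $Q_0\geqslant0$. This applies to every $\mathscr F^\sigma$. It also applies to $(\mathscr F^\vee,\varphi^{-1})$, whose matrix $Q_0$ is $Q_0'/q$ by the symmetry. ∎

**4.2.2. Proposition.** *The matrix $\begin{pmatrix}Q&-T_0^*\\-T_0&Q'\end{pmatrix}$ is positive semidefinite.*

*Proof.* Put $H=Q^{-1/2}T_0^*Q'^{-1}T_0Q^{-1/2}$. We must show that $\|H\|\leqslant1$. The $i$-th moment of $\omega$ lies between $0$ and $2^i$. By 4.2.1 we therefore have, for every embedding of $E$,
$$C\geqslant0,\qquad0\leqslant C'\leqslant q\,Q'^{\otimes\nu}.$$

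Take $d=[E:\mathbf Q]\dim\mathrm{Sym}^\nu V$ and $y=\Pi(\nu,d)+q$. Both grow polynomially in $\nu$. The operator $yQ'^{\otimes\nu}-C'$ is positive definite and at most $yQ'^{\otimes\nu}$. After conjugation by $(Q^{1/2})^{\otimes\nu}$, the operator $\Theta_y$ is thus Hermitian and at least $y^{-1}H^{\otimes\nu}$.

It preserves the symmetric tensors, where its eigenvalues are non-negative and one of them is at least $\|H\|^\nu/y$. The eigenvalues of each $\sigma(\Theta_y)$ are non-negative for the same reason.

Let $\mu_1,\dots,\mu_d$ list the eigenvalues of all the $\sigma(\Theta_y)$ on symmetric tensors, with multiplicity. Their sum is the trace from $E$ to $\mathbf Q$ of an element of $E$, so it is rational. By 4.1.2,
$$\|H\|^\nu\leqslant y\,\Pi(\nu,d).$$
The right-hand side is polynomial in $\nu$. Letting $\nu\to\infty$ gives $\|H\|\leqslant1$. ∎

**4.2.3.** Add the positive semidefinite matrix $K$ of 3.1.2 to the matrix of 4.2.2. We obtain
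$$\begin{pmatrix}n+2\rho&-T^*\\-T&q(n'+2\rho)\end{pmatrix}\geqslant0,$$
that is, $\|T\|^2\leqslant q(n+2\rho)(n'+2\rho)$. Every irreducible representation of $\Gamma$ occurs in $V$, so Theorem 1.1.3 follows. ∎

## Appendix A. Two lemmas on monodromy

**A.1. Lemma.** *Let $(t,v)$ be coordinates at a point $x$ of a smooth surface $Y$, and $D=\{v=0\}$. Let $\mathscr A$ be lisse where a function $h\in\mathscr O_{Y,x}$ is invertible, with $h|_D\neq0$. Suppose that the residual representation of a lattice in $\mathscr A$ is trivialized by the roots of a monic polynomial $P$ over $\mathscr O_{Y,x}$ whose discriminant divides $h$. Then, after more than $2\,\mathrm{ord}_x(h|_D)$ blow-ups along $D$ at $x$, all sections of $\mathscr A$ and $\mathscr A^\vee$ on $D$ are flat at the point above $x$.*

*Proof.* In the last chart we have $v=t^mw$, and $h$ is a power of $t$ times a unit. Let $L$ be the splitting field of $P|_D$ over the strictly local field of $D$. Since $P\equiv P|_D\pmod{t^m}$, Hensel's lemma shows that $P$ splits on the base change of the strictly local chart to $\mathscr O_L$.

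There the monodromy of $\mathscr A$ is a pro-$\ell$ group. By Abhyankar's lemma it is generated by that of the curve $w=0$. The inertia group of $D$ surjects onto the Galois group of $L$, so it generates the whole local monodromy. ∎

Such $h$ and $P$ exist whenever $\mathscr A$ is lisse at the generic point of $D$. One takes a primitive element of the residual covering there, and clears denominators.

**A.1.1.** Now fix a sheaf on an open subset of an affine space, lisse at the generic point of a subvariety $B'$. Choose $h$ and $P$ with polynomial coefficients in the same way, with $h|_{B'}\neq0$. Pull them back by a polynomial map of degree $\leqslant\delta$ from the plane, which sends a horizontal or vertical line $D$ into $B'$ but not into $\{h=0\}$.

The orders of $h|_D$ at finite points add up to $O(\delta)$. At the point at infinity of $D$ in $\mathbf P^1\times\mathbf P^1$, rescaling the roots by $t^{O(\delta)}$ makes $P$ integral, and the resulting order is again $O(\delta)$. So $O(\delta)$ blow-ups in all suffice along $D$, with a constant independent of the map.

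**A.2. Lemma.** *Let $\mathscr A$ be lisse on a dense open subset of $\mathbf A^N_{\bar k}$. Let $g_i,\omega_i\in\bar k[u]$, with $\omega_i\neq0$. For $(w,w')$ in a dense open subset of $\mathbf A^{2N}$, the inverse image of $\mathscr A$ under*
$$\gamma(u)=\big(g_i(u)+\omega_i(u)(w_i+uw'_i)\big)_{1\leqslant i\leqslant N}$$
*has the same monodromy group as $\mathscr A$.*

*Proof.* The Frattini subgroup of a compact $\ell$-adic Lie group is open. So it suffices to show that one connected finite étale covering stays connected on the general curve.

Where $u\neq u'$ and no $\omega_i$ vanishes at $u$ or $u'$, the map $(u,u',w,w')\mapsto(u,u',\gamma(u),\gamma(u'))$ is an isomorphism. Hence the fibre square, over the space of parameters $(w,w')$, of the family of covering curves is irreducible. The generic covering curve is therefore geometrically irreducible, and so is the general one. ∎

## Bibliography

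### Abbreviations

[BBD] A. Beilinson, J. Bernstein and P. Deligne, *Faisceaux pervers*, Astérisque 100, 1982.

[SGA 4½] P. Deligne, *Cohomologie étale*, Lecture Notes in Math. 569, 1977.

[SGA 5] *Cohomologie ℓ-adique et fonctions L*, Lecture Notes in Math. 589, 1977.

### Other references

[Artin 1962] M. Artin, Some numerical criteria for contractability of curves on algebraic surfaces, *Amer. J. Math.* 84.

[arXiv:2612.41063] *A proof of Ustimenko's eigenvalue conjecture for the graphs D(k,q) via Bruhat–Tits quotients*, preprint.

[Beilinson and Bernstein 1993] A. Beilinson and J. Bernstein, A proof of Jantzen conjectures, *Adv. Soviet Math.* 16.

[Corlette 1988] K. Corlette, Flat G-bundles with canonical metrics, *J. Differential Geom.* 28.

[de Cataldo and Migliorini 2002] M. A. de Cataldo and L. Migliorini, The hard Lefschetz theorem and the topology of semismall maps, *Ann. Sci. École Norm. Sup.* 35.

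[Deligne 1973] P. Deligne, Les constantes des équations fonctionnelles des fonctions L, Lecture Notes in Math. 349.

[Deligne 1974] P. Deligne, La conjecture de Weil I, *Publ. Math. IHÉS* 43.

[Deligne 1980] P. Deligne, La conjecture de Weil II, *Publ. Math. IHÉS* 52.

[Forey, Fresán and Kowalski 2021] A. Forey, J. Fresán and E. Kowalski, *Arithmetic Fourier transforms over finite fields*, arXiv:2109.11961.

[Grothendieck 1958] A. Grothendieck, Sur une note de Mattuck–Tate, *J. reine angew. Math.* 200.

[Illusie 1994] L. Illusie, Autour du théorème de monodromie locale, Astérisque 223.

[Katz 1986] N. Katz, Local-to-global extensions of representations of fundamental groups, *Ann. Inst. Fourier* 36.

[Katz 1988] N. Katz, *Gauss sums, Kloosterman sums, and monodromy groups*, Ann. of Math. Studies 116.

[Lafforgue 2002] L. Lafforgue, Chtoucas de Drinfeld et correspondance de Langlands, *Invent. Math.* 147.

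[Morgenstern 1994] M. Morgenstern, Existence and explicit constructions of q+1 regular Ramanujan graphs for every prime power q, *J. Combin. Theory Ser. B* 62.

[Mumford 1961] D. Mumford, The topology of normal singularities of an algebraic surface and a criterion for simplicity, *Publ. Math. IHÉS* 9.

[Orgogozo and Riou 2023] F. Orgogozo and J. Riou, *Cycle caractéristique sur une puissance symétrique d'une courbe et déterminant de la cohomologie étale*, arXiv preprint.

[Pham and Xue 2026] T. Pham and B. Xue, *On the finite field spherical restriction conjecture in four dimensions: the sharp endpoint and applications*, arXiv:2606.03627.

[Saito 2017] T. Saito, Wild ramification and the cotangent bundle, *J. Algebraic Geom.* 26.

[Sawin et al. 2023] W. Sawin, A. Forey, J. Fresán and E. Kowalski, Quantitative sheaf theory, *J. Amer. Math. Soc.* 36.

[Tian and Xiao 2019] Y. Tian and L. Xiao, Tate cycles on some quaternionic Shimura varieties mod p, *Duke Math. J.* 168.

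[Varshavsky 2007] Y. Varshavsky, Lefschetz–Verdier trace formula and a generalization of a theorem of Fujiwara, *Geom. Funct. Anal.* 17.

[Weil 1948] A. Weil, *Sur les courbes algébriques et les variétés qui s'en déduisent*, Hermann.
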